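\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\title{Cube Complexes and the Bottom of the Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Ric{{\rm Ric}}
\def\Ent{{\rm Ent}}
\def\Hess{{\rm Hess}}
\def\SO{{\rm SO}}
\def\SL{{\rm SL}}
\def\Sp{{\rm Sp}}
\def\V{{\cal V}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\begin{document}
\maketitle

\section{Introduction}

The {\em bottom of the spectrum} of a complete Riemannian manifold $N$ is
$$\lambda_0(N)=\inf\left\{\frac{\int_N|\nabla\varphi|^2}{\int_N\varphi^2}\ :\ 0\neq\varphi\in C_c^\infty(N)\right\}.$$
This number cannot decrease when $N$ is replaced by a covering space. If $\Gamma$ is a torsion-free discrete group of isometries of ${\bf H}^n$ with critical exponent $\delta(\Gamma)$, then (see \cite{Su})
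\begin{equation}\label{sullivan}
\lambda_0({\bf H}^n/\Gamma)=\frac{(n-1)^2}{4}-\max\left\{\delta(\Gamma)-\frac{n-1}{2},\,0\right\}^2 .
\end{equation}
When $\Gamma$ is convex cocompact, $\delta(\Gamma)$ is also the Hausdorff dimension of the limit set.

Lackenby, Long and Reid \cite{LLR} showed that a closed hyperbolic $3$-manifold group which is LERF satisfies the Lubotzky-Sarnak Conjecture, that is, it fails to have Property $\tau$. They use separability to pass from infinite covers with small $\lambda_0$ to finite covers with small first eigenvalue. The infinite covers, supplied by Bowen \cite{Bo1}, have free fundamental groups, and \cite{LLR} ends by asking whether convex cocompact free groups can make $\lambda_0$ arbitrarily small in higher dimensions. A free group is assembled from trivial groups by HNN-extensions, so this is a case of a more general problem.

\begin{question}\label{question}
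Suppose that a discrete group of isometries is assembled from some of its subgroups by amalgamations and HNN-extensions. By how much can this lower $\lambda_0$?
\end{question}

Amenable extensions do not lower it at all (\cite{Br}, \cite{BMP}). Classical Schottky groups cannot make $\lambda_0$ arbitrarily small in any dimension $n\geq3$, by Phillips-Sarnak \cite{PS} and Doyle \cite{Do}. Bowen \cite{Bo2} extended this to all discrete free groups when $n\geq 4$ is even, using $L^2$-Betti numbers, and asked what happens for odd $n$ and as $n\to\infty$. For a lattice $A*_CB$ in $\SO(n,1)$, Shalom \cite{Sh} proved that $\delta(C)\geq n-2$ (see also \cite{BCG}). In infinite covolume the edge group can be trivial, and it is the vertex groups that have to be compared with $\Gamma$.

We answer Question \ref{question} up to a logarithmic factor. The loss is governed by a lower bound for the Ricci curvature, and the dimension of the manifold plays no part.

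Some terminology is needed for the statement. A group of isometries is a {\em covering group} if it acts freely and properly discontinuously. Actions on CAT(0) cube complexes are by cubical automorphisms, and are not assumed to be proper or cocompact. The stabilizer of $v$ is denoted $\Gamma_v$. A subgroup $H<\Gamma$ is {\em co-amenable} if $\ell^2(\Gamma/H)$ has almost invariant vectors. This holds if $H$ has finite index, or is normal with amenable quotient.

\begin{theorem}\label{main}
Let $X$ be a complete connected Riemannian manifold with $\Ric\geq-\kappa$, where $\kappa>0$, and let $\Gamma$ be a covering group of $X$. Suppose that $\Gamma$ acts on a CAT(0) cube complex of dimension $d$, and let $\mu$ be the infimum of $\lambda_0(X/\Gamma_v)$ over the vertices $v$.

Then
$$\mu-150\,d\,\kappa\,\log(2+\mu/\kappa)\ \leq\ \lambda_0(X/\Gamma)\ \leq\ \mu .$$
\end{theorem}

For cubulated subgroups of semisimple Lie groups the logarithm can be removed. The resulting bound is optimal apart from the value of the constant (see \S4).

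\begin{theorem}\label{symmetric}
Let $X$ be a symmetric space of non-compact type with $\Ric\geq-\kappa$, and let $\Gamma$ be a torsion-free discrete group of isometries of $X$. Suppose that $\Gamma$, or a co-amenable subgroup of $\Gamma$, acts on a CAT(0) cube complex of dimension $d$ with amenable vertex stabilizers.

Then $\lambda_0(X/\Gamma)\geq\lambda_0(X)-100\,d\,\kappa$.
\end{theorem}

The point is that $\lambda_0(X)$ is typically of the order of $\kappa\dim X$, so that in high dimensions the loss is a small fraction of the whole. For the metric given by the Killing form, $\kappa=1/2$ and the loss is at most $50d$, whatever the Lie group. For instance, $\lambda_0(X)=(k^2-1)/24$ for $\SL(k,{\bf R})$. In real hyperbolic space we obtain the following.

\begin{corollary}\label{cubulated}
If $X={\bf H}^n$ in Theorem \ref{symmetric}, then
$$\delta(\Gamma)\leq\frac{n-1}{2}+10\sqrt{d(n-1)}.$$
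In particular, if $\delta(\Gamma)\geq(\frac12+\epsilon)(n-1)$ with $\epsilon>0$, then $d\geq\epsilon^2(n-1)/100$.
\end{corollary}

Theorem \ref{main} gives a counterpart to Shalom's theorem in arbitrary covolume. It says that a critical exponent well above $(n-1)/2$ is almost entirely carried by a single vertex group of any splitting.

\begin{corollary}\label{splitting}
Let $\Gamma$ be a torsion-free discrete group of isometries of ${\bf H}^n$, $n\geq3$, with $\delta(\Gamma)\geq(\frac12+\epsilon)(n-1)$ for some $\epsilon>0$. If $\Gamma$ acts on a CAT(0) cube complex of dimension $d$, then
$$\delta(\Gamma)\leq\max\left\{\sup_v\delta(\Gamma_v),\,\frac{n-1}{2}\right\}+\frac{150\,d\log n}{\epsilon}.$$
\end{corollary}

One may take $d=1$ in Corollary \ref{cubulated} for free groups. The same is true for surface groups, free-by-cyclic groups and (by virtual fibering \cite{Ag}) closed hyperbolic $3$-manifold groups, since these have free co-amenable subgroups. So the question of \cite{LLR} has a negative answer in all large dimensions, and the limit sets in question have at most about half the dimension that was hoped for.

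\begin{corollary}\label{schottky}
Let $D_n$ be the supremum of the Hausdorff dimensions of the limit sets of convex cocompact free subgroups of $\SO(n,1)$. Then
$$\frac{n-1}{2}\leq D_n\leq\frac{n-1}{2}+10\sqrt{n-1}.$$
\end{corollary}

We close the introduction with a word on the method. In finite volume, results of this kind come from vanishing theorems for $L^2$ cohomology, as in \cite{Sh} and in the theorem of Li and Wang on ends \cite{LW}. In infinite volume one would like to run a Bochner argument with the measure $\varphi^2dx$, where $\varphi$ nearly realizes $\lambda_0$. This fails, because the measure can have narrow necks where the group splits. We therefore first decompose it, cutting along every neck for which the gain in entropy outweighs the cost in Fisher information. The pieces that remain satisfy a Poincar\'e inequality which replaces the missing curvature bound.

The idea of improving a measure by conditioning on noisy observations comes from Eldan's stochastic localization \cite{El}, in the form given to it in \cite{EM} and \cite{CE}. The exhaustion used to reach a decomposition that cannot be improved is the ordering principle of \cite{BB}, and the last step is a weighted estimate of Agmon type.

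\section{Three preliminary propositions}

In \S2 and \S\S3.1--3.2, $X$ is as in Theorem \ref{main}, scaled so that $\kappa=1$, and $\Gamma$ is a covering group of $X$. Let $\Delta={\rm div}\,\nabla$, let $P=e^{\Delta/2}$, and let $p(x,y)$ be the symmetric kernel of $P$. Set
$$\Ent f=P(f\log f)-Pf\log Pf,\qquad a=1-e^{-1},\qquad c=(e-1)/2 .$$
The curvature hypothesis is used through the identity $P1=1$ and the following pointwise inequalities (\cite{BGL}, \S3.2 and Theorems 4.7.2 and 5.5.2):
\begin{align}
\Ent f&\leq c\,P(|\nabla f|^2/f),\label{lsi}\\
a\,|\nabla Pf|^2&\leq P(f^2)-(Pf)^2,\label{revp}\\
a\,|\nabla Pf|^2&\leq 2\,Pf\cdot\Ent f.\label{revlsi}
\end{align}
By approximation, (\ref{lsi}) holds for all $f\geq0$ with $\sqrt f\in W^{1,2}_{\rm loc}$, wherever $Pf$ is finite, and the other two hold for all bounded measurable $f\geq0$. The same inequalities hold for the heat operator of a measure $e^{-W}dx$ with $\Ric+\Hess\,W\geq-1$.

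Fix a Borel fundamental domain $D\subset X$. When $\Gamma$ preserves a measure on a product having $X$ as a factor, $\int_*$ denotes the integral of an invariant function over a fundamental domain. The choice of domain is immaterial. In particular, if there are two factors $X$, either of them may be restricted to $D$.

A {\em $\Gamma$-mixture} is a standard Borel $\Gamma$-space $\Omega$ together with a $\Gamma$-invariant measure
$$dm=f(x,\omega)\,dx\,d\nu(\omega)$$
on $X\times\Omega$, where $\nu$ is $\sigma$-finite and $\sqrt{f(\cdot,\omega)}\in W^{1,2}_{\rm loc}(X)$ for almost every $\omega$, such that the {\em mass} and the {\em Fisher information}
$$|m|=\int_*dm,\qquad I(m)=\int_*|\nabla\log f|^2\,dm=4\int_{D\times\Omega}|\nabla\sqrt f|^2\,dx\,d\nu$$
are finite. The operators $\nabla$ and $P$ always act in the $X$ variable, and invariant null sets are discarded without comment. The measure $m$ determines $f$ up to a factor depending only on $\omega$. So it determines the vector field $\xi=\nabla\log f$, which is therefore equivariant. We call $m$ {\em compactly supported} if its projection to $X/\Gamma$ is.\\[\baselineskip]
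{\bf Remark:}~An invariant measure $m$ of finite mass is a mixture if and only if there is an equivariant vector field $\xi(x,\omega)\in T_xX$ with $\int_*|\xi|^2dm<\infty$ and
\begin{equation}\label{score}
\int\alpha(\omega)\big({\rm div}\,Y+\langle Y,\xi\rangle\big)\,dm=0
\end{equation}
for all bounded Borel functions $\alpha$ and all smooth compactly supported vector fields $Y$. Indeed, (\ref{score}) says that almost every conditional measure $m_\omega$ on $X$ has distributional gradient $\xi m_\omega$. A measure whose gradient is a measure has a density $f$. Then $\nabla f=\xi f$ and $|\xi|^2f$ are locally integrable, whence $\sqrt f\in W^{1,2}_{\rm loc}$.\\[\baselineskip]
Let $d\hat m=p(x,y)\,dm(x,\omega)\,dy$. We think of $y$ as a noisy observation of $x$. The projection of $\hat m$ to the variables $(y,\omega)$ is $Pf\,dy\,d\nu$, which has mass $|m|$. Given $(y,\omega)$, the conditional law of $x$ is
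$$dm_{y,\omega}(x)=\frac{p(x,y)f(x,\omega)}{Pf(y,\omega)}\,dx .$$
Define
$$R(m)=\int_{D\times\Omega}\Ent f\,dy\,d\nu=\int_*\log\frac{f(x,\omega)}{Pf(y,\omega)}\,d\hat m .$$
By (\ref{lsi}), $0\leq R(m)\leq c\,I(m)$. Now fix $\theta\in(0,1/2]$, and set
$$\Phi(m)=I(m)-2\theta R(m),\qquad\beta(\Gamma)=\inf_{m\neq0}\frac{\Phi(m)}{|m|},$$
the infimum being over all $\Gamma$-mixtures. Note that
\begin{equation}\label{coercive}
\Phi(m)\geq\big(1-\theta(e-1)\big)I(m)\geq I(m)/8 .
\end{equation}
The invariant $\beta$ is a substitute for $\lambda_0$ which behaves better under splittings.

If $U\subset\Omega$ is an invariant Borel set, the restriction $m_U$ of $m$ to $X\times U$ is a mixture, and its mass, $I$ and $R$ are countably additive in $U$. A mixture $m'$ {\em refines} $m$ if some equivariant Borel map $\Omega'\to\Omega$ pushes $m'$ forward to $m$. In that case $f$ is an average of the functions $f'(\cdot,\omega')$. Hence $\xi$ is the conditional expectation of $\xi'$ given $(x,\omega)$, and $R(m')\geq R(m)$ by the convexity of $\Ent$.

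Our refinements are built as follows. Let $Z$ be a standard Borel $\Gamma$-space with a $\sigma$-finite measure $\zeta$. A {\em channel} for $m$ is a Borel map $q$ from $X\times\Omega$ to the non-negative unit vectors of $L^2(\zeta)$, such that the probability measures $q(x,\omega)^2\zeta$ depend equivariantly on $(x,\omega)$. It has {\em cost at most $J$} if there are Borel maps $q_N$ to the unit sphere, locally Lipschitz in $x$ but not necessarily equivariant, and an invariant function $j$, such that
$$q_N\to q\quad\hbox{and}\quad|\nabla q_N|^2\leq j\quad m\hbox{-almost everywhere},\qquad4\int_*j\,dm\leq J .$$
Here $|\nabla q_N|^2$ is summed over an orthonormal frame. For a map $u$ from $X\times\Omega$ to an affine Hilbert space, write
$$V(u)=\int_{D\times\Omega}\left(\iint\|u(x,\omega)-u(x',\omega)\|^2\,dm_{y,\omega}(x)\,dm_{y,\omega}(x')\right)Pf\,dy\,d\nu .$$

\begin{proposition}\label{channel}
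Let $q$ be a channel for $m$ of cost at most $J<\infty$. Then the measure $m^q=q^2\,(m\times\zeta)$ on $X\times\Omega\times Z$ is a mixture refining $m$, and
$$\Phi(m^q)\leq\Phi(m)+J-\theta\,V(q).$$
\end{proposition}

\noindent{\bf Proof:}~The measure $m^q$ is invariant and projects to $m$. Since $\|q_N\|=1$, for almost every $\omega$ we have
$$|\nabla(\sqrt f\,q_N)|^2=|\nabla\sqrt f|^2+f|\nabla q_N|^2\leq|\nabla\sqrt f|^2+fj ,$$
and the right hand side is locally integrable. The maps $\sqrt f\,q_N$ converge to $\sqrt f\,q$ in $L^2_{\rm loc}(X;L^2(\zeta))$. By weak lower semicontinuity on each ball, the limit is in $W^{1,2}_{\rm loc}$ and obeys the same bound. Fubini's theorem now shows that $m^q$ is a mixture with $I(m^q)\leq I(m)+J$.

Let $\bar q(y,\omega)\geq0$ be the unit vector with $\bar q(y,\omega)^2=\int q(x,\omega)^2\,dm_{y,\omega}(x)$. Then $P(fq^2)=\bar q^2Pf$, so
$$R(m^q)-R(m)=\int_*\left(\int_Zq^2\log\frac{q^2}{\bar q^2}\,d\zeta\right)d\hat m\geq\int_*\|q(x,\omega)-\bar q(y,\omega)\|^2\,d\hat m\geq\frac{V(q)}2 .$$
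The first inequality follows from $\log r\geq1-1/r$. The second holds because the mean square distance of a random vector from any fixed vector is at least half its mean square distance from an independent copy.\qed

\bigskip
From now on, fix a smooth function $\psi\geq0$ on $X$ whose $\Gamma$-translates form a locally finite partition of unity.

\begin{proposition}\label{subgroups}
{\rm(i)} If $m$ is a $\Gamma$-mixture and there is an equivariant Borel map from $\Omega$ to a countable $\Gamma$-set $Z$, then $\Phi(m)\geq|m|\inf_{z\in Z}\beta(\Gamma_z)$.

{\rm(ii)} The infimum defining $\beta(\Gamma)$ may be taken over compactly supported mixtures.

{\rm(iii)} If $H<\Gamma$ then $\beta(H)\geq\beta(\Gamma)$, with equality when $H$ is co-amenable.
\end{proposition}

\noindent{\bf Proof:}~For (i), additivity reduces us to the case $Z=\Gamma/H$. Let $\Omega_0$ be the fibre over the trivial coset. A fundamental domain for $H$ in $X\times\Omega_0$ is one for $\Gamma$ in $X\times\Omega$. So $m$ restricts to an $H$-mixture with the same mass, $I$ and $R$, and (i) follows. Every $H$-mixture arises in this way, by inducing it to $\Gamma$. This gives the inequality in (iii).

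For (ii), let $\phi:X/\Gamma\to[0,\pi/2]$ be $\epsilon$-Lipschitz, equal to $0$ on a given compact set and to $\pi/2$ outside a larger one. Then $(\cos\phi,\sin\phi)$ is a channel to a two-point set, of cost at most $4\epsilon^2|m|$. Since $\Phi\geq0$, Proposition \ref{channel} gives $\Phi(m\cos^2\phi)\leq\Phi(m)+4\epsilon^2|m|$. The mass of $m\cos^2\phi$ can be made as close to $|m|$ as we please.

Lastly, let $H$ be co-amenable and $m$ compactly supported. Given a unit vector $w\geq0$ in $\ell^2(\Gamma/H)$, put $u(x)=\sum_\gamma\psi(\gamma^{-1}x)\,\gamma w$. On a compact subset of $X$ only finitely many $\gamma$ contribute. So as $w$ runs through almost invariant vectors, $\|u\|\to1$ and $\nabla u\to0$ uniformly there. Thus $u/\|u\|$ is a channel to $\Gamma/H$ of arbitrarily small cost. Proposition \ref{channel} and (i) give $\beta(H)|m|\leq\Phi(m)$, and (ii) completes the proof.\qed

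\begin{proposition}\label{compare}
We have
$$4\big(1-\theta(e-1)\big)\lambda_0(X/\Gamma)\leq\beta(\Gamma)\leq4(1-\theta)\lambda_0(X/\Gamma).$$
If $X$ is a symmetric space of non-compact type, then the trivial group satisfies $\beta(1)\geq4(1-\theta)\lambda_0(X)$.
\end{proposition}

\noindent{\bf Proof:}~Write $\lambda=\lambda_0(X/\Gamma)$. A mixture $m$ refines its projection to $X$, which by (\ref{score}) is given by a function $f_0$ with $\sqrt{f_0}\in W^{1,2}(X/\Gamma)$. As $X/\Gamma$ is complete,
$$I(m)\geq4\int_{X/\Gamma}|\nabla\sqrt{f_0}|^2\geq4\lambda|m| .$$
With (\ref{coercive}), this gives the lower bound.

For the upper bound, take $\Omega$ to be a point and $f=\varphi^2$ with $\varphi\in C_c^\infty(X/\Gamma)$. Let $1<r\leq2$. If $F$ solves the Dirichlet heat equation with initial value $f$ on a large compact domain in $X/\Gamma$, then
$$\frac{d}{dt}\int F^r=-\frac{4(r-1)}{r}\int|\nabla F^{r/2}|^2\leq-\frac{4(r-1)}{r}\,\lambda\int F^r .$$
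Exhausting $X/\Gamma$ by such domains gives $\int(Pf)^r\leq e^{-2\lambda(r-1)/r}\int f^r$. Both sides equal $|m|$ at $r=1$. Differentiating there, which is justified by monotone convergence of the difference quotients, we get
$$R(m)=\int f\log f-\int Pf\log Pf\geq2\lambda|m| .$$
Hence $\Phi(m)\leq4\int|\nabla\varphi|^2-4\theta\lambda\int\varphi^2$, and we take the infimum over $\varphi$.

Now let $X$ be symmetric, let $\rho$ be half the sum of the positive restricted roots with multiplicity, and put $h=2|\rho|$. We use two standard facts: $\lambda_0(X)=h^2/4$, and the Busemann function $b$ of a ray in the direction of $\rho$ is smooth and convex, with $|\nabla b|=1$ and $\Delta b=h$. Thus $e^{-hb}$ is harmonic, and $u\mapsto e^{hb}P(e^{-hb}u)$ is the time $1/2$ heat operator of the measure $e^{-2hb}dx$. Since $b$ is convex, (\ref{lsi}) holds for this operator.

Let $m$ be a mixture for the trivial group. Apply (\ref{lsi}) to $e^{hb}f$ at the point $y$, multiply by $e^{-hb(y)}$, and integrate over $y$ and $\omega$. The result is
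$$R(m)+h\int\big(b(x)-b(y)\big)\,d\hat m\leq c\int|\nabla\log f+h\nabla b|^2\,dm .$$
As $Pb=b+h/2$, the second term on the left equals $-h^2|m|/2$. For almost every $\omega$, both $f$ and $\nabla f$ are integrable on $X$, so $\int\langle\nabla f,\nabla b\rangle=-h\int f$. The integral on the right is therefore $I(m)-h^2|m|$, and in particular this quantity is non-negative. It follows that
$$\Phi(m)\geq(1-2\theta c)\big(I(m)-h^2|m|\big)+(1-\theta)h^2|m|\geq(1-\theta)h^2|m|,$$
which is the last assertion.\qed

\section{Proof of Theorems \ref{main} and \ref{symmetric}}

Throughout this section, $g=13\log(20/\theta)$.

\subsection{}
The main step is to show that one layer of walls lowers $\beta$ by a bounded amount.

\begin{proposition}\label{walls}
Let $\Gamma$ act on a countable set $S$, and let $A\subset S$ be such that $\gamma A\,\triangle\,A$ is finite for every $\gamma\in\Gamma$. Let $\V$ be the countable $\Gamma$-set of all $B\subset S$ with $B\,\triangle\,A$ finite, and let $\beta_*$ be the infimum of $\beta(\Gamma_z)$ over $z\in S\sqcup\V$.

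Then $\beta(\Gamma)\geq\beta_*-4g$.
\end{proposition}

We argue by contradiction. If the proposition fails, we can choose $\Lambda>\beta(\Gamma)$ and $0<\tau<1/8$ with $(1-8\tau)\beta_*\geq\Lambda+4g$. Call a mixture {\em labelled} if its space $\Omega$ maps equivariantly to $S$ or to $\V$. By (\ref{coercive}) and Proposition \ref{subgroups}(i), every labelled mixture $m''$ satisfies
\begin{equation}\label{labelled}
\Phi(m'')-\tau I(m'')\geq(\Lambda+4g)\,|m''| .
\end{equation}

\begin{lemma}\label{stable}
There is a compactly supported mixture $m$ with $\Phi(m)<\Lambda|m|$ and the following property. Whenever a refinement of $m$ is divided into two parts $m'$ and $m''$ by an invariant Borel partition of its parameter space,
\begin{equation}\label{stability}
\Phi(m')\geq\Phi(m)-\Lambda|m''|-\tau I(m'').
\end{equation}
\end{lemma}

\noindent{\bf Proof:}~Consider pairs $(m,U)$, where $m$ is a mixture and $U\subset\Omega$ is an invariant Borel set, and put
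$$\Psi(m,U)=\Phi(m_U)-\Lambda|m_U|+\tau I(m_{\Omega\setminus U}).$$
By (\ref{coercive}), $\Psi(m,U)\geq\tau I(m)-\Lambda|m|$. Say that $(m',U')$ {\em succeeds} $(m,U)$ if $m'$ refines $m$ by a map which carries $U'$ into $U$. This relation is reflexive and transitive, and it preserves the total mass.

By Proposition \ref{subgroups}(ii), there is a compactly supported $m_0$ with $\Phi(m_0)<\Lambda|m_0|$. Take $U_0=\Omega_0$, so that $\Psi(m_0,U_0)<0$. Given $(m_k,U_k)$, choose a successor $(m_{k+1},U_{k+1})$ at which $\Psi$ is no larger, and is within $2^{-k}$ of its infimum over all successors. Then $\tau I(m_k)\leq\Lambda|m_0|$ for all $k$.

Let $\Omega$ be the inverse limit of the $\Omega_k$. Kolmogorov's extension theorem, applied over $D$, gives an invariant measure $m_\infty$ on $X\times\Omega$ projecting to each $m_k$. The vector fields $\xi_k$ form an $L^2$-bounded martingale on the finite measure space $(D\times\Omega,m_\infty)$, so they converge in $L^2$ to a field $\xi$, which extends equivariantly. This field satisfies (\ref{score}) when $\alpha$ factors through some $\Omega_k$, and hence for all $\alpha$ by the monotone class theorem. So $m_\infty$ is a mixture.

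Regard the $U_k$ as a decreasing sequence of subsets of $\Omega$, with intersection $U$. The terms of $\Psi(m_k,U_k)$ involving mass and Fisher information converge to the corresponding terms of $\Psi(m_\infty,U)$. For the remaining term,
$$R\big((m_k)_{U_k}\big)\leq R\big((m_\infty)_{U_k}\big)\leq R\big((m_\infty)_U\big)+c\,I\big((m_\infty)_{U_k\setminus U}\big),$$
and the last summand tends to $0$. Hence $\Psi(m_\infty,U)\leq\lim\Psi(m_k,U_k)<0$.

A successor of $(m_\infty,U)$ succeeds every $(m_k,U_k)$, so its value of $\Psi$ is at least $\Psi(m_{k+1},U_{k+1})-2^{-k}$ for every $k$. Thus no successor has a smaller value than $(m_\infty,U)$.

Let $m=(m_\infty)_U$. Then $\Phi(m)<\Lambda|m|$. Given $m'$ and $m''$, we obtain a successor by leaving $\Omega\setminus U$ unchanged and taking the parameter space of $m'$ as the distinguished set. Comparing the values of $\Psi$ gives (\ref{stability}).\qed

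\bigskip
Fix this mixture $m$. A {\em system} is a family $u=(u_s)_{s\in S}$ of non-negative Borel functions on $X\times\Omega$, each locally Lipschitz in $x$, with $u_{\gamma s}(\gamma x,\gamma\omega)=u_s(x,\omega)$. We write $\|u\|^2=\sum_su_s^2$, and define the {\em energy}
$$E(u)=\int_*\sum_s|\nabla u_s|^2\,dm .$$

\begin{lemma}\label{gap}
If $u$ is a system with $\|u\|<\infty$ almost everywhere, then
$$g\int_*\|u\|^2\,dm\leq E(u).$$
\end{lemma}

\noindent{\bf Proof:}~We may assume that $E(u)<\infty$. For $\epsilon>0$, consider the channel
$$q=\frac{(1,\sqrt\epsilon\,u)}{\sqrt{1+\epsilon\|u\|^2}}$$
to the set $\{0\}\sqcup S$. Let $q_N$ be given by the same formula, with all but the first $N$ coordinates of $u$ replaced by zero. Radial projection to the unit sphere is $1$-Lipschitz outside the unit ball, so the cost is at most $4\epsilon E(u)$.

Let $m'$ and $m''$ be the parts of $m^q$ over $0$ and over $S$. Proposition \ref{channel} gives $\Phi(m')+\Phi(m'')\leq\Phi(m)+4\epsilon E(u)$. Since $m''$ is labelled, (\ref{stability}) and (\ref{labelled}) yield $g|m''|\leq\epsilon E(u)$. That is,
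$$g\int_*\frac{\|u\|^2}{1+\epsilon\|u\|^2}\,dm\leq E(u).$$
Now let $\epsilon\to0$.\qed

\bigskip
A {\em cut} is a system $\chi$ of finite energy, with values in $[0,1]$, such that $\chi-1_A\in\ell^2(S)$ almost everywhere. An example is
$$\chi(x)=\sum_\gamma\psi(\gamma^{-1}x)\,1_{\gamma A}.$$
Its gradient is locally bounded in $\ell^2(S)$, so its energy is finite because $m$ is compactly supported.

\begin{lemma}\label{cuts}
Every cut $\chi$ satisfies
$$E(\chi)\geq\frac{4g|m|}{\pi^2}\qquad\hbox{and}\qquad V(\chi)\leq\frac{\pi^2}{2\theta}\,E(\chi).$$
\end{lemma}

\noindent{\bf Proof:}~Fix $0<\epsilon\leq1$. Given $z\in[0,1]^S$ with $z-1_A\in\ell^2(S)$, form a random subset of $S$ by including each $s$ independently with probability $\sin^2(\pi z_s/2)$. By the Borel-Cantelli lemma, this subset lies in $\V$ almost surely. Now erase each coordinate of its indicator function independently with probability $1-\epsilon$. This gives a probability measure $\sigma_z$ on $\{0,1,*\}^S$, depending equivariantly on $z$. It is a convex combination of the countably many measures $\sigma_{1_B}$, $B\in\V$. So all the $\sigma_z$ are absolutely continuous with respect to one probability measure $\zeta$, and we write $\sigma_z=Q(z)^2\zeta$ with $Q(z)\geq0$.

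As these are product measures,
$$\langle Q(z),Q(z')\rangle=\prod_s\Big(1-\epsilon+\epsilon\cos\frac{\pi(z_s-z_s')}{2}\Big).$$
Since $r^2\leq1-\cos(\pi r/2)\leq\pi^2r^2/8$ for $|r|\leq1$, it follows that
\begin{equation}\label{hellinger}
2\big(1-e^{-\epsilon\|z-z'\|^2}\big)\leq\|Q(z)-Q(z')\|^2\leq\frac{\pi^2\epsilon}{4}\,\|z-z'\|^2 .
\end{equation}
Let $q=Q\circ\chi$. We approximate $q$ by replacing all but the first $N$ coordinates of $\chi$ with those of $1_A$. The upper bound in (\ref{hellinger}) then shows that $q$ is a channel of cost at most $\pi^2\epsilon E(\chi)$.

When $\epsilon=1$ nothing is erased, so $m^q$ is labelled by $\V$. By (\ref{labelled}) and Proposition \ref{channel},
$$(\Lambda+4g)|m|\leq\Phi(m^q)\leq\Phi(m)+\pi^2E(\chi)<\Lambda|m|+\pi^2E(\chi),$$
which is the first assertion.

For every $\epsilon$, (\ref{stability}) with $m''=0$ gives $\Phi(m^q)\geq\Phi(m)$. So $\theta V(q)\leq\pi^2\epsilon E(\chi)$, by Proposition \ref{channel}. The lower bound in (\ref{hellinger}) and Fatou's lemma give $\liminf_{\epsilon\to0}V(q)/\epsilon\geq2V(\chi)$. This proves the second assertion.\qed

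\begin{lemma}\label{improve}
For every cut $\chi$ there is a cut $\chi'$ with $E(\chi')\leq0.97\,E(\chi)$.
\end{lemma}

\noindent{\bf Proof:}~We first smooth $\chi$, and then sharpen it. Put
$$\bar\chi_s(y,\omega)=\int\chi_s(x,\omega)\,dm_{y,\omega}(x),\qquad\eta_s=P\bar\chi_s .$$
Then $\eta$ is a system with values in $[0,1]$. By Jensen's inequality and (\ref{revp}) respectively, each of the quantities $\|\eta-\chi\|^2$ and $a\sum_s|\nabla\eta_s|^2$ is bounded at $(x,\omega)$ by
$$\int_Xp(x,y)\,\|\bar\chi(y,\omega)-\chi(x,\omega)\|^2\,dy .$$
The integral $\int_*$ of this function against $m$ is $V(\chi)/2$, as one sees by using the fundamental domain $y\in D$. Lemma \ref{cuts} therefore shows that $\eta$ is a cut, and that
\begin{equation}\label{smooth}
E(\eta)\leq\frac{\pi^2}{4a\theta}\,E(\chi).
\end{equation}

Let $v_s=\min\{\eta_s,1-\eta_s\}$. Apply (\ref{revlsi}) to $\bar\chi_s$ and to $1-\bar\chi_s$, noting that $r\log r\leq0$ on $[0,1]$. This gives
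\begin{equation}\label{gradient}
|\nabla v_s|^2\leq\frac2a\,v_s^2\log\frac1{v_s}.
\end{equation}
Put $t=\sqrt{\theta/20}$ and $u_s=\max\{v_s^2,\,tv_s\}$. Since $u_s\leq|\eta_s-1_A(s)|$, Lemma \ref{gap} applies to $u$. Set
$$E_1=\int_*\sum_{s:\,v_s>t}4v_s^2\,|\nabla v_s|^2\,dm .$$
Then $E_1\leq E(\eta)<\infty$ and $E(u)\leq E_1+t^2E(\eta)$. By (\ref{gradient}) and Lemma \ref{gap},
$$E_1\leq\frac8a\log\frac1t\int_*\|u\|^2\,dm\leq\frac{4}{13a}\,E(u)\leq\frac12\big(E_1+t^2E(\eta)\big).$$
Hence $E_1\leq t^2E(\eta)$.

Define $T:[0,1]\to[0,1]$ by $T(0)=0$ and
$$T'(r)=\frac{4\min\{r,1-r\}}{1-4t^2}\quad\hbox{for }t<r<1-t,\qquad T'(r)=0\quad\hbox{otherwise}.$$
This function is Lipschitz and $T(1)=1$, so $\chi'_s=T\circ\eta_s$ defines a cut. Since $1-4t^2\geq0.9$, (\ref{smooth}) gives
$$E(\chi')=\frac{4E_1}{(1-4t^2)^2}\leq\frac{4}{0.81}\cdot\frac{\theta}{20}\cdot\frac{\pi^2}{4a\theta}\,E(\chi)=\frac{\pi^2}{16.2\,a}\,E(\chi),$$
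and $\pi^2/(16.2\,a)<0.97$.\qed

\bigskip
\noindent{\bf Proof of Proposition \ref{walls}:}~Cuts exist, so by Lemma \ref{improve} there are cuts of arbitrarily small energy. Since $|m|>0$, this contradicts the first assertion of Lemma \ref{cuts}.\qed

\subsection{}
We now induct on the dimension of the cube complex. For the facts about hyperplanes used here, see \cite{Sa}.

\begin{proposition}\label{cubes}
If $\Gamma$ acts on a CAT(0) cube complex $C$ of dimension at most $d$, then $\beta(\Gamma)\geq\inf_v\beta(\Gamma_v)-4gd$, where $v$ runs over the vertices of $C$.
\end{proposition}

\noindent{\bf Proof:}~There is nothing to prove when $d=0$. Let $d\geq1$, write $\beta_0=\inf_v\beta(\Gamma_v)$, and fix a vertex $o$. Let $S$ be the set of half-spaces which contain some but not all of the orbit $\Gamma o$, and let $A$ consist of those which contain $o$. The set $S$ is countable, and $|\gamma A\,\triangle\,A|$ is twice the combinatorial distance from $o$ to $\gamma o$. So Proposition \ref{walls} applies.

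Suppose that $H$ is the stabilizer of some $B\in\V$. Then $|\gamma A\,\triangle\,A|\leq2|A\,\triangle\,B|$ for $\gamma\in H$, so $H$ has a bounded orbit. As $C$ is a complete CAT(0) space, $H$ fixes a point \cite{BH}, and so a finite index subgroup of $H$ fixes a vertex. Proposition \ref{subgroups}(iii) gives $\beta(H)\geq\beta_0$.

Suppose instead that $H$ is the stabilizer of a half-space. Then $H$ acts on the bounding hyperplane, which is a CAT(0) cube complex of dimension at most $d-1$. Its vertices are midpoints of edges of $C$. An element of $H$ fixing such a midpoint fixes both ends of the edge, so the vertex stabilizers of this action lie in vertex stabilizers of $C$. By induction and Proposition \ref{subgroups}(iii), $\beta(H)\geq\beta_0-4g(d-1)$.

Thus $\beta_*\geq\beta_0-4g(d-1)$, and Proposition \ref{walls} finishes the induction.\qed

\bigskip
\noindent{\bf Proof of Theorem \ref{main}:}~The statement is invariant under scaling, so take $\kappa=1$. The upper bound is the monotonicity of $\lambda_0$ under coverings \cite{BMP}. For the lower bound we may assume that $d\geq1$. Propositions \ref{compare} and \ref{cubes} give
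$$(1-\theta)\,\lambda_0(X/\Gamma)\geq\big(1-\theta(e-1)\big)\mu-13d\log(20/\theta).$$
Choosing $\theta=1/(2+\mu)$, we obtain
$$\mu-\lambda_0(X/\Gamma)\leq2(e-2)+26d\log\big(20(2+\mu)\big)\leq150\,d\log(2+\mu).$$
This is the required bound.\qed

\bigskip
\noindent{\bf Proof of Theorem \ref{symmetric}:}~Again take $\kappa=1$, and now let $\theta=1/2$. Let $H$ be the co-amenable subgroup which acts on the cube complex. By Proposition \ref{subgroups}(iii), $\beta(H)=\beta(\Gamma)$, and $\beta(H_v)=\beta(1)$ for every vertex $v$. Propositions \ref{compare} and \ref{cubes} give
$$2\lambda_0(X/\Gamma)\geq\beta(H)\geq\beta(1)-52d\log40\geq2\lambda_0(X)-52d\log40 .$$
Since $26\log40<100$, the theorem follows.\qed

\subsection{}
For the corollaries we return to ${\bf H}^n$ with curvature $-1$, so that $\kappa=n-1$.

\bigskip
\noindent{\bf Proof of Corollary \ref{cubulated}:}~Combine Theorem \ref{symmetric} with (\ref{sullivan}).\qed

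\bigskip
\noindent{\bf Proof of Corollary \ref{splitting}:}~Put $s=\delta(\Gamma)-(n-1)/2$, and let $s_0\leq s$ be the supremum of $\max\{\delta(\Gamma_v)-(n-1)/2,0\}$ over the vertices. We have $2+\mu/\kappa\leq2+(n-1)/4\leq n$. So Theorem \ref{main} and (\ref{sullivan}) give
$$s(s-s_0)\leq s^2-s_0^2\leq150\,d\,(n-1)\log n .$$
Now divide by $s\geq\epsilon(n-1)$.\qed

\bigskip
\noindent{\bf Proof of Corollary \ref{schottky}:}~A free group acts freely on a tree, so the upper bound is Corollary \ref{cubulated} with $d=1$.

The lower bound is classical (compare \cite{Be}), and we include the argument. A half-space at a large distance $\ell/2$ from a point $o$ subtends a ball of angular radius comparable to $e^{-\ell/2}$. So for a constant $c_n>0$ there are $k\geq c_ne^{(n-1)\ell/2}$ lines through $o$ such that the $2k$ half-spaces orthogonal to them at distance $\ell/2$ have disjoint closures. The translations of length $\ell$ along these lines generate a Schottky group. A word of length $i$ moves $o$ by at most $i\ell$, so the critical exponent is at least $\ell^{-1}\log(2k-1)$. Let $\ell\to\infty$.\qed

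\section{Final Comments}

\noindent{\bf 1.}~The dependence on $d$ and $\kappa$ in Theorem \ref{symmetric} cannot be improved. Let $\Gamma$ be a product of $d$ free lattices, acting on $X=({\bf H}^2)^d$ and freely on a product of $d$ trees. Then $\kappa=1$ and $\lambda_0(X)-\lambda_0(X/\Gamma)=d/4$. Multiplying $X$ by a further symmetric space gives such examples in arbitrarily large dimensions. We do not know whether the logarithm in Theorem \ref{main} is needed, or whether $D_n-(n-1)/2$ is unbounded.\\[\baselineskip]
\noindent{\bf 2.}~We have not proved or disproved the Lubotzky-Sarnak Conjecture in any new case. What Theorem \ref{symmetric} shows is that the subgroups needed for the method of \cite{LLR} must be complicated. If a sequence of torsion-free discrete groups has $\lambda_0({\bf H}^n/\Gamma_i)\to0$, then for large $i$ the group $\Gamma_i$ cannot act properly on a CAT(0) cube complex of dimension less than $(n-1)/400$. With our constants this says nothing when $n\leq401$.\\[\baselineskip]
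\noindent{\bf 3.}~Corlette \cite{Co} showed that a discrete subgroup of $\Sp(n,1)$, $n\geq2$, which is not a lattice has critical exponent at most $4n$, whereas lattices have exponent $4n+2$. In this setting $\kappa=4n+8$, and the analogue of (\ref{sullivan}) in \cite{Co} turns Theorem \ref{symmetric} into the bound
$$\delta(\Gamma)\leq2n+1+20\sqrt{d(n+2)} .$$
So for cubulated subgroups of bounded dimension, the gap grows linearly with $n$.\\[\baselineskip]
\noindent{\bf 4.}~It is natural to ask whether Theorem \ref{symmetric} remains true with $d$ the cohomological dimension of $\Gamma$. Our proof depends on walls, and gives no information about groups with Property T.

\end{document}
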